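\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate,tikz}
\usepackage[margin=1in]{geometry}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\pP}[1]{\mathrm{Prob}\left[#1\right]}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\hZ}{\widehat Z}
\DeclareMathOperator{\tr}{tr}

\title{Optimal Bounds for Restricted Isometries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 2005, Cand\`es and Tao showed that a Gaussian matrix with $O(s\log(N/s))$ rows nearly preserves the norm of every $s$-sparse vector in $\R^N$. This order is known to be necessary for a fixed error $\epsilon$, but the known lower bounds capture neither the leading constant nor its dependence on $\epsilon$. We determine both. For every fixed $0<\epsilon<1$, as $N/s\to\infty$ with $s$ at least polylogarithmic in $N/s$, the least possible number of rows is asymptotic to $s\log(N/s)/I(\epsilon)$ for an explicit function $I(\epsilon)=\epsilon^2/4+O(\epsilon^4)$. In this range, no matrix does asymptotically better than a rescaled Gaussian one. We also find the order of the least number of rows, uniformly in all parameters, when $\epsilon\le 1/2$ and $s\ge\max\{2,\log(1/\epsilon)\}$.
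\end{abstract}

\section{Introduction}

In 2005, Cand\`es and Tao \cite{CT} introduced the condition on which much of compressed sensing rests. A vector is \emph{$s$-sparse} if at most $s$ of its entries are nonzero. A matrix $A\in\R^{m\times N}$ has the \emph{restricted isometry property} of order $s$ with error $\epsilon$, or is \emph{$(s,\epsilon)$-RIP}, if
\begin{equation}\label{eq:rip}
(1-\epsilon)\|x\|^2\le\|Ax\|^2\le(1+\epsilon)\|x\|^2\qquad\text{for every $s$-sparse }x\in\R^N.
\end{equation}
Throughout, $\|\cdot\|$ is the Euclidean or operator norm, $\|\cdot\|_F$ is the Frobenius norm, and logarithms are natural. If $\epsilon<1/3$, for instance, then every $s$-sparse $x$ can be recovered from $Ax$ by linear programming \cite{CZ}. Random matrices have the property with very few rows.

\begin{theorem}[{\cite{CT,BDDW}, see also \cite[Chapter 9]{FR}}]\label{thm:classical}
There is an absolute constant $C$ such that an $(s,\epsilon)$-RIP matrix in $\R^{m\times N}$ exists whenever $0<\epsilon<1$ and $m\ge C\epsilon^{-2}s\log(eN/s)$.
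\end{theorem}

Each row is a measurement, so one would like to know whether a carefully designed matrix can use fewer rows than a random one. Let
\[
m_0(N,s,\epsilon)=\min\{m:\text{some matrix in $\R^{m\times N}$ is $(s,\epsilon)$-RIP}\}.
\]
Precise upper bounds come from Gaussian matrices, whose restricted isometry constants were estimated by Blanchard, Cartis, and Tanner \cite{BCT} and by Bah and Tanner \cite{BT}. To state the resulting bound, put
\[
J(\lambda)=\frac{\lambda-1-\log\lambda}{2},\qquad
\kappa=\frac1{2\epsilon}\log\frac{1+\epsilon}{1-\epsilon},\qquad
\lambda_\pm=(1\pm\epsilon)\kappa .
\]
The factor $\kappa$ is chosen so that $J(\lambda_-)=J(\lambda_+)$, and hence $\lambda_-<1<\lambda_+$. We denote the common value by
\[
I(\epsilon)=J(\kappa)-\tfrac14\log(1-\epsilon^2)=\tfrac14\epsilon^2+O(\epsilon^4).
\]
Then $m_0\le(1+o(1))\,s\log(N/s)/I(\epsilon)$ as $N/s\to\infty$.

There are two standard lower bounds. Packing arguments, related to the width estimates of Garnaev and Gluskin \cite{GG}, give $m_0\ge cs\log(eN/s)$ for $\epsilon\le1/2$ and $s\ge2$. A trace argument gives $m_0\ge c\min\{N,\epsilon^{-2}s\}$, see \cite[Chapters 6 and 10]{FR}. The first misses the factor $\epsilon^{-2}$, and the second misses the logarithm. Even for fixed $\epsilon$, the constants are far apart. At $\epsilon=1/2$, the bound in \cite{DDEK} is about $0.14\,s\log(N/s)$, while $1/I(1/2)\approx13.5$. Figure \ref{fig:line} shows the gap.

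The corresponding questions for Johnson-Lindenstrauss (JL) embeddings are better understood. The optimal order of the dimension for finite sets is known through the work of Larsen and Nelson \cite{LN}, Alon and Klartag \cite{AK}, and Jain \cite{Jain}. For random maps that preserve each fixed vector with probability $1-\delta$, Burr, Gao, and Knoll \cite{BGK}, refining Kane, Meka, and Nelson \cite{KMN}, found the exact threshold $4\epsilon^{-2}\log(1/\delta)$. These results do not determine $m_0$. The reduction of Krahmer and Ward \cite{KW} turns an RIP matrix into a JL distribution with $\delta=e^{-cs}$, which again yields only the order $\epsilon^{-2}s$.

\begin{figure}[ht]
\centering
\begin{tikzpicture}
\draw[-latex] (-6,0)--(6,0) node[right]{$m$};
\draw (-2.3,.1)--(-2.3,-.1) node[below]{$cs\log(N/s)$};
\draw (2.3,.1)--(2.3,-.1) node[below]{$s\log(N/s)/I(\epsilon)$};
\draw[thick] (-6,.45)--(-2.3,.45) node[midway,above]{ruled out by packing};
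\draw[thick,dashed] (-2.1,.45)--(2.1,.45) node[midway,above]{ruled out here};
\draw[thick,-latex] (2.3,.45)--(6,.45) node[midway,above]{Gaussian matrices};
\end{tikzpicture}
\caption{The number of rows of an $(s,\epsilon)$-RIP matrix, for fixed $\epsilon$ and large $N/s$.}\label{fig:line}
\end{figure}

Our main result is that the Gaussian bound is the true threshold.

\begin{theorem}\label{thm:main}
There is an absolute constant $C_0$ with the following property. For every fixed $0<\epsilon<1$, if $N/s\to\infty$ and $s\ge(\log(N/s))^{C_0}$, then
\[
\frac{m_0(N,s,\epsilon)}{s\log(N/s)}\longrightarrow\frac1{I(\epsilon)} .
\]
\end{theorem}

We call a sequence of pairs $(N,s)$ as in the theorem \emph{admissible}. Every sequence with $(\log N)^{C_0}\le s=o(N)$ is admissible. For small $\epsilon$, the threshold is about $4\epsilon^{-2}s\log(N/s)$, which is the threshold of \cite{BGK} with $1/\delta$ replaced by the number of supports. Our second result gives up the constant, but lets $\epsilon$ vary and $s$ be much smaller.

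\begin{theorem}\label{thm:order}
There are absolute constants $c,C>0$ such that, for $0<\epsilon\le\frac12$ and $\max\{2,\log(1/\epsilon)\}\le s\le N$,
\[
c\le\frac{m_0(N,s,\epsilon)}{\min\{N,\ \epsilon^{-2}s\log(eN/s)\}}\le C .
\]
\end{theorem}

We do not settle the range $s=o(\log(1/\epsilon))$. Unit vectors whose inner products are at most $\mu=\epsilon/s$ in absolute value form an $(s,\epsilon)$-RIP matrix. Extending Theorem \ref{thm:order} to that range would therefore improve Alon's bound $m\ge c\mu^{-2}\log N/\log(1/\mu)$ for nearly orthogonal vectors \cite{Alon} by an unbounded factor.

The proof of Theorem \ref{thm:main} starts from the idea of \cite{KMN,BGK}. There, $\|Ax\|^2$ is split into a radial factor that does not depend on the singular values of $A$ and an angular factor that does. The angular factor cannot compensate for both a large and a small radial factor. That argument needs $x$ to be uniform on the sphere, and our task is to reproduce the splitting with sparse $x$. Section \ref{sec:threshold} isolates the condition we need and deduces Theorem \ref{thm:main} from it. Section \ref{sec:sparse} constructs sparse random vectors that meet the condition, and Section \ref{sec:conc} proves the estimates for this construction. Section \ref{sec:small}, which can be read on its own, proves Theorem \ref{thm:order}.

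\section{The Asymptotic Threshold}\label{sec:threshold}

In Sections \ref{sec:threshold}--\ref{sec:conc}, we write $L=\log(N/s)$ and take all limits along an admissible sequence.

\subsection{Radial and Angular Factors}

Let $\bar c(A)=\|A\|_F^2/N$ be the mean squared length of the columns of $A$. For motivation, suppose that $A$ has rank $m<N$, let $P$ be the projection onto its row space, and let $x$ be uniform on $S^{N-1}$. Then
\[
\|Ax\|^2=\beta\,\|Av\|^2,\qquad\text{where}\quad\beta=\|Px\|^2\quad\text{and}\quad v=Px/\|Px\| .
\]
As shown in \cite{KMN,BGK}, the radial factor $\beta$ has a Beta distribution, and $v$ is uniform and independent of $\beta$. Consequently,
\[
\E\left[\|Ax\|^2\ \middle|\ \beta=\lambda m/N\right]=\lambda\,\bar c(A).
\]
This is the identity that we ask sparse vectors to imitate.

\begin{definition}
A matrix $A$ \emph{realizes} $\lambda>0$ with error $\alpha$ if there is a random $s$-sparse vector $X$ with
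\[
\left|\E\|X\|^2-1\right|\le\alpha\qquad\text{and}\qquad\left|\E\|AX\|^2-\lambda\,\bar c(A)\right|\le\alpha .
\]
\end{definition}

When $N$ is much larger than $m$, the variable $\beta$ deviates as far as $\lambda m/N$ with probability roughly $e^{-mJ(\lambda)}$, and there are roughly $e^{sL}$ supports. This suggests that $\lambda$ can be realized when $mJ(\lambda)<sL$. Theorem \ref{thm:realize} confirms this for every matrix that is bounded on sparse vectors.

\subsection{Upper Bound: Rescaled Gaussian Matrices}

The upper bound is the usual union bound (compare \cite{BDDW,BCT}), which we include to identify the constant.

\begin{theorem}\label{thm:upper}
Fix $\eta>1/I(\epsilon)$ and let $m\ge\eta sL$. If $G\in\R^{m\times N}$ has independent standard normal entries, then $A=G/\sqrt{\kappa m}$ is $(s,\epsilon)$-RIP with probability tending to $1$.
\end{theorem}

\begin{proof}
Choose $0<\theta<1/2$ so small that $\epsilon'=(1-2\theta)\epsilon$ satisfies $(1-\epsilon')\kappa<1<(1+\epsilon')\kappa$ and $\eta I'>1$, where $I'=\min_\pm J((1\pm\epsilon')\kappa)$. For a unit vector $x$, the variable $\|Gx\|^2$ is chi-squared with $m$ degrees of freedom. Chernoff's bound gives
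\[
\pP{\left|\|Ax\|^2-1\right|>\epsilon'}\le2e^{-mI'}.
\]
For each support of size $s$, take a $\theta$-net of its unit sphere with at most $(3/\theta)^s$ points. A quadratic form that is bounded by $\epsilon'$ on the net is bounded by $\epsilon'/(1-2\theta)=\epsilon$ on the sphere. Thus, the failure probability is at most $2(3e/\theta)^se^{sL-mI'}$, which tends to $0$.
\end{proof}

\subsection{Lower Bound for Arbitrary Matrices}

The next lemma is the two-case argument of \cite{BGK} in our setting.

\begin{lemma}\label{lem:cases}
Let $0<\lambda_1<\lambda_-$ and $\lambda_2>\lambda_+$. There is $\alpha>0$, depending only on $\epsilon,\lambda_1,\lambda_2$, such that no $(s,\epsilon)$-RIP matrix realizes both $\lambda_1$ and $\lambda_2$ with error $\alpha$.
\end{lemma}

\begin{proof}
If an $(s,\epsilon)$-RIP matrix $A$ realizes $\lambda$ with error $\alpha$, then taking expectations in Inequality (\ref{eq:rip}) gives
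\[
1-\epsilon-3\alpha\le\lambda\,\bar c(A)\le1+\epsilon+3\alpha .
\]
If $\bar c(A)\ge1/\kappa$, then $\lambda_2\bar c(A)\ge\lambda_2/\kappa>1+\epsilon$. If $\bar c(A)<1/\kappa$, then $\lambda_1\bar c(A)<\lambda_1/\kappa<1-\epsilon$. Either case is a contradiction for small $\alpha$.
\end{proof}

\begin{theorem}\label{thm:lower}
Fix $0<\eta<1/I(\epsilon)$ and let $m=\lfloor\eta sL\rfloor$. Suppose that, for each fixed $\lambda>0$ with $\eta J(\lambda)<1$, all $(s,\epsilon)$-RIP matrices in $\R^{m\times N}$ realize $\lambda$ with error $o(1)$. Then eventually there is no $(s,\epsilon)$-RIP matrix with at most $m$ rows.
\end{theorem}

\begin{proof}
Since $\eta J(\lambda_\pm)<1$, there are $0<\lambda_1<\lambda_-$ and $\lambda_2>\lambda_+$ with $\eta J(\lambda_i)<1$ for $i=1,2$. Lemma \ref{lem:cases} then excludes matrices with exactly $m$ rows. A matrix with fewer rows can be padded with zero rows.
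\end{proof}

Theorem \ref{thm:realize} below verifies the hypothesis of Theorem \ref{thm:lower}. We obtain the following restatement of Theorem \ref{thm:main}.

\begin{cor}
Fix $0<\epsilon<1$ and $\eta>0$. The following hold eventually along every admissible sequence.
\begin{enumerate}[(a)]
\item If $\eta I(\epsilon)>1$, then some matrix with $\lceil\eta sL\rceil$ rows is $(s,\epsilon)$-RIP.
\item If $\eta I(\epsilon)<1$, then no matrix with at most $\eta sL$ rows is $(s,\epsilon)$-RIP.
\end{enumerate}
\end{cor}

\section{Sparse Vectors with a Prescribed Radial Factor}\label{sec:sparse}

This section and the next prove the following statement.

\begin{theorem}\label{thm:realize}
Fix $\lambda,\eta>0$ with $\eta J(\lambda)<1$, and let $m=\lfloor\eta sL\rfloor$. Suppose that $A\in\R^{m\times N}$ satisfies $\|Ax\|^2\le2\|x\|^2$ for all $s$-sparse $x$. Then $A$ realizes $\lambda$ with error $o(1)$, uniformly in $A$.
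\end{theorem}

We choose $s$ signed columns one after another. Each is the sum of its conditional mean and an innovation $\zeta_l$, and we steer the mean of the $l^{\text{th}}$ column toward $\sum_{t<l}\gamma_{lt}\zeta_t$. Sequential choices were used by Gamarnik and Li \cite{GL} to find submatrices of a Gaussian matrix with a large average, where they fall short of the optimum by a constant factor. Here, unequal coefficients remove the loss. The first lemma supplies these coefficients and the numbers $\gamma_{lt}$, which are modeled on the Cholesky factor of a rank-one perturbation of the identity.

\begin{lemma}\label{lem:triangular}
Fix $\lambda>0$ and $\tau>2J(\lambda)$. For all large $s$, there are a unit vector $x\in\R^s$ and a strictly lower triangular matrix $\Gamma=(\gamma_{lt})\in\R^{s\times s}$ such that
\[
\max_{l,t}|\gamma_{lt}|=O(1/s),\qquad\max_l\sum_t\gamma_{lt}^2\le\frac\tau s,\qquad\|x+\Gamma^Tx\|^2=\lambda+O(1/s).
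\]
\end{lemma}

\begin{proof}
Put $a=\lambda-1$, $b=\tau-2J(\lambda)>0$, and $f(z)=a^2z/(1+az)+b$. On $[0,1]$, the function $f$ is nondecreasing and at least $b$, and its integral is $a-\log(1+a)+b=\tau$. Choose $0=z_0<\dots<z_s=1$ so that $f$ has integral $\tau/s$ on each $[z_{l-1},z_l]$. Set
\[
x_l=\sqrt{z_l-z_{l-1}},\qquad\gamma_{lt}=\frac{a\,x_lx_t}{1+az_t}\quad(t<l).
\]
Then $\|x\|=1$ and $x_l^2\le\tau/(bs)$, which gives the first claim. Comparing a Riemann sum with its integral, we get, for large $s$,
\[
\sum_{t<l}\gamma_{lt}^2=x_l^2\left(\frac{a^2z_{l-1}}{1+az_{l-1}}+O(1/s)\right)\le x_l^2f(z_{l-1})\le\frac\tau s .
\]
Finally, $\sum_{l>t}x_l^2=1-z_t$, so $(x+\Gamma^Tx)_t=\lambda x_t/(1+az_t)$. The squares of these entries sum to $\lambda^2\int_0^1(1+az)^{-2}dz+O(1/s)=\lambda+O(1/s)$.
\end{proof}

Fix $\tau>2J(\lambda)$ and $0<\delta<1/3$ with $\eta\tau<2(1-3\delta)$, and take $x$ and $\Gamma$ from the lemma. Put
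\[
m'=(1+1/L)m,\qquad H=e^{(1-\delta)L},\qquad\Delta=s^{-1/2}+e^{-\delta^2L}.
\]
For large $L$ and every $l$, we then have
\begin{equation}\label{eq:budget}
m'\sum_t\gamma_{lt}^2\le2(1-3\delta)L .
\end{equation}
We write $F\lessapprox F'$ if $F\le CL^aF'$, where the exponent $a$ is absolute and $C$ depends only on $\lambda,\eta,\tau,\delta$. Only finitely many exponents occur below. We take $C_0$ larger than four times the largest of them, so that every quantity shown to be $\lessapprox\sqrt\Delta$ tends to $0$.

\subsection{Removing the Singular Values}

Let $a_1,\dots,a_N$ be the columns of $A$, and define
\[
\Sigma=\frac1NAA^T,\qquad R=\left(\Sigma+\frac1{mL}\mathrm{Id}\right)^{-1}.
\]
Thus $\tr\Sigma=\bar c(A)\le2$ and $\|R\|\le mL\lessapprox s$. The matrix $R$ lets us measure correlations essentially as if $A$ were a multiple of a projection. As in leverage score sampling \cite{SS}, we give column $j$ the probability
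\[
p_j=\frac{a_j^TRa_j+m'-\tr(R\Sigma)}{Nm'} .
\]
These numbers sum to $1$. Since $0\le\tr(R\Sigma)\le m$ and $\|a_j\|^2\le2$, they satisfy
\begin{equation}\label{eq:p}
\frac1{L+1}\le Np_j\le2L+1 .
\end{equation}

Let $\Omega=\{1,\dots,N\}\times\{\pm1\}$. For $\omega=(j,\sigma)\in\Omega$, put
\[
\pi(\omega)=\frac{p_j}2,\qquad v_\omega=\frac{\sigma e_j}{\sqrt{Np_j}},\qquad u_\omega=Av_\omega ,
\]
where $e_j$ is the $j^{\text{th}}$ standard basis vector. For a function $D$ on $\Omega$, write $\pi[D]=\sum_\omega\pi(\omega)D(\omega)$ and $\Sigma[D]=\pi[Duu^T]$. Directly from the definitions,
\begin{equation}\label{eq:isotropic}
\pi[u]=0,\qquad\Sigma[1]=\Sigma,\qquad\pi\left[\|v\|^2\right]=1,\qquad u_\omega^TR\Sigma Ru_\omega\le u_\omega^TRu_\omega\le m' .
\end{equation}
Also, $\|v_\omega\|\lessapprox1$ and $\|u_\omega\|\lessapprox1$.

\subsection{Choosing the Columns}

For each future step $l$, we maintain a weight function $Z_{l,t}$ on $\Omega$. It is updated by small linear tilts, as in Eldan's stochastic localization \cite{Eldan}, except that the tilts are driven by the columns already chosen. To keep the distributions spread out, we trim a function $Z$ to
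\[
\hZ=\frac{Z\,\mathbf 1_{\{0\le Z\le H\}}}{\max\left\{1,\ \pi\left[Z\,\mathbf 1_{\{0\le Z\le H\}}\right]\right\}} .
\]

Start with $Z_{l,0}=1$ for $1\le l\le s$. Let $\E_{t-1}$ denote expectation conditioned on the first $t-1$ steps. For $t=1,\dots,s$, do the following.
\begin{enumerate}[(i)]
\item Draw $\omega_t=\omega$ with probability $\pi(\omega)\hZ_{t,t-1}(\omega)$. With the remaining probability, set $\omega_t=*$, where $v_*=0$ and $u_*=0$. Put
\[
\bar u_t=\E_{t-1}u_{\omega_t},\qquad\zeta_t=u_{\omega_t}-\bar u_t,\qquad Q_t=\E_{t-1}\zeta_t\zeta_t^T .
\]
\item Put $\chi_t(\omega)=\max\{1,\ u_\omega^TRQ_tRu_\omega/m'\}^{-1/2}$. For every $l>t$, put $W_{l,t}=\chi_t\hZ_{l,t-1}$ and
\begin{equation}\label{eq:update}
Z_{l,t}(\omega)=Z_{l,t-1}(\omega)+\gamma_{lt}W_{l,t}(\omega)\ip{u_\omega}{R\zeta_t}.
\end{equation}
\end{enumerate}
The function $W_{l,t}$ is determined before $\omega_t$ is drawn, so each $Z_{l,t}(\omega)$ is a martingale in $t$ with mean $1$. Our $s$-sparse vector is
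\[
X=\sum_{l=1}^sx_lv_{\omega_l}.
\]
In Section \ref{sec:conc}, we prove the following estimates, uniformly in the indices:
\begin{align}
\E\left(\pi\left[|Z_{l,t}-\hZ_{l,t}|\right]\right)^2&\lessapprox\Delta,\label{eq:A}\\
\E\|Q_t-\Sigma\|_F^2&\lessapprox\Delta/s,\label{eq:B}\\
\E\|r_l\|^2&\lessapprox\Delta/s,\qquad\text{where }r_l=\bar u_l-\sum_{t<l}\gamma_{lt}\Sigma R\zeta_t .\label{eq:C}
\end{align}
The first says that trimming removes little. The second says that tilting hardly changes the covariance, and it replaces the independence of the angular factor. The third says that the means follow $\Gamma$.

\begin{proof}[Proof of Theorem \ref{thm:realize}]
We have $\E\|v_{\omega_l}\|^2=\E\,\pi[\hZ_{l,l-1}\|v\|^2]$. Without trimming, this equals $1$ by Equation (\ref{eq:isotropic}). By Inequality (\ref{eq:A}), it is therefore $1+o(1)$, uniformly in $l$. Conditioned on the past, $\omega_l$ takes any given value in $\Omega$ with probability $\lessapprox H/N\le\Delta/s$. Hence $|\E\ip{v_{\omega_t}}{v_{\omega_l}}|\lessapprox\Delta/s$ for $t<l$. Since $(\sum_l|x_l|)^2\le s$, we conclude that $\E\|X\|^2=1+o(1)$.

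Next, put $y=\Gamma^Tx$ and $T_t=x_t\mathrm{Id}+y_t\Sigma R$. The matrices $T_t$ are symmetric, and
\[
\sum_t\|T_t\|^2\le\sum_t(|x_t|+|y_t|)^2=O(1).
\]
By the definition of $r_l$,
\[
AX=\sum_lx_l(\zeta_l+\bar u_l)=\sum_tT_t\zeta_t+\sum_lx_lr_l .
\]
By Inequality (\ref{eq:C}) and Cauchy--Schwarz, the last sum has mean square $\lessapprox\Delta$. The first sum has orthogonal terms, so its mean square is $\sum_t\E\tr(T_t^2Q_t)$. By Inequality (\ref{eq:B}), replacing $Q_t$ by $\Sigma$ changes this by at most
\[
\sum_t\|T_t\|^2\sqrt m\ \E\|Q_t-\Sigma\|_F\lessapprox\sqrt\Delta .
\]
On an eigenvector of $\Sigma$ with eigenvalue $\sigma$, the matrix $\Sigma R$ acts as a scalar $g\in[0,1]$ with $(1-g)\sigma\le1/(mL)$. Summing over the $m$ eigenvalues gives
\[
\left|\tr(T_t^2\Sigma)-(x_t+y_t)^2\tr\Sigma\right|\le2(|x_t|+|y_t|)^2/L .
\]
Therefore $\E\|AX\|^2=\|x+y\|^2\tr\Sigma+o(1)=\lambda\,\bar c(A)+o(1)$.
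\end{proof}

\section{Concentration Bounds for the Weights}\label{sec:conc}

We keep the notation of Section \ref{sec:sparse} and prove Inequalities (\ref{eq:A})--(\ref{eq:C}).

\subsection{Bounds for Spread Measures}

The hypothesis on $A$ enters through one deterministic lemma.

\begin{lemma}\label{lem:spread}
Let $D$ be a function on $\Omega$ with $|D|\lessapprox H$, and put $d=\pi[|D|]$. For every $w\in\R^m$,
\begin{enumerate}[(a)]
\item $\pi\left[|D|\ip wu^2\right]\lessapprox(\Delta+d)\|w\|^2/s$,
\item $\|\pi[Du]\|^2+\|\Sigma[D]\|_F^2\lessapprox(\Delta+d)^2/s$, and
\item $\pi\left[|D|\,|\ip wu|^3\right]\lessapprox\Delta\|w\|^3/s$, provided that $d\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $T\subset\Omega$ have $s$ elements. A vector $\sum_{\omega\in T}z_\omega v_\omega$ is $s$-sparse and, by Inequality (\ref{eq:p}), has squared norm at most $2(L+1)\|z\|^2$. Applying $A$ and passing to the adjoint, we obtain
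\[
\sum_{\omega\in T}\ip w{u_\omega}^2\le B\|w\|^2,\qquad B=4(L+1).
\]
Let $T$ index the $s$ largest values of $|\ip w{u_\omega}|$. Outside $T$, we then have $\ip w{u_\omega}^2\le B\|w\|^2/s$. Put $\nu(\omega)=\pi(\omega)|D(\omega)|$. Summing separately over $T$ and its complement gives, for $k\ge2$,
\[
\sum_\omega\nu(\omega)|\ip w{u_\omega}|^k\le(B\|w\|^2)^{k/2}\left(\max\nu+d\,s^{-k/2}\right).
\]
Since $\max\nu\lessapprox H/N\le\Delta/s$, this proves (a) and (c). Part (b) follows from (a), because
\[
\ip w{\pi[Du]}^2\le d\,\pi\left[|D|\ip wu^2\right]
\quad\text{and}\quad
\|\Sigma[D]\|_F^2\le\sum_{\omega,\omega'}\nu(\omega)\nu(\omega')\ip{u_\omega}{u_{\omega'}}^2 .\qedhere
\]
\end{proof}

The lemma applies with $d\le1$ to every $\hZ_{l,t}$ and $W_{l,t}$. Since $Q_t=\Sigma[\hZ_{t,t-1}]-\bar u_t\bar u_t^T$ is positive semidefinite, the following bounds always hold:
\begin{equation}\label{eq:sure}
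\|\bar u_t\|^2\lessapprox1/s,\qquad\|Q_t\|\lessapprox1/s,\qquad\|RQ_tR\|\lessapprox s,\qquad\|\gamma_{lt}R\zeta_t\|\lessapprox1 .
\end{equation}
A weight $Z_{l,t}(\omega)$ stops changing once it leaves $[0,H]$. The last bound in (\ref{eq:sure}) thus shows that $|Z_{l,t}|\lessapprox H$, so the lemma also applies to $Z_{l,t}-\hZ_{l,t}$.

\subsection{Bounds on the Trimmed Mass}

\begin{lemma}\label{lem:A}
Inequality (\ref{eq:A}) holds for $0\le t<l\le s$.
\end{lemma}

\begin{proof}
Fix $l$ and suppress it from the notation. We bound the weight above $H$, the negative weight, and the total weight.

Fix $\omega$ and write $Z_i(\omega)=Z_{i-1}(\omega)(1+\xi_i)$. Here $\xi_i=b_i\chi_i(\omega)\gamma_i\ip{u_\omega}{R\zeta_i}$, where $b_i\in[0,1]$ is determined by the first $i-1$ steps. By the definition of $\chi_i$ and Lemma \ref{lem:spread}(c),
\[
\E_{i-1}\xi_i=0,\qquad\E_{i-1}\xi_i^2\le m'\gamma_i^2,\qquad
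\E_{i-1}|\xi_i|^3\le8\,\E_{i-1}|\ip{\gamma_iRu_\omega}{u_{\omega_i}}|^3\lessapprox\Delta/s .
\]
For $1\le p\le2$ and all real $\xi$, we have $|1+\xi|^p\le1+p\xi+\frac{p(p-1)}2\xi^2+C|\xi|^3$ with an absolute constant $C$. This is Taylor's theorem for $|\xi|\le1/2$, and it is immediate otherwise. Take $p=1+\delta$ and iterate. By Inequality (\ref{eq:budget}),
\[
\E|Z_t(\omega)|^{1+\delta}\le\exp\left(\delta(1+\delta)(1-3\delta)L+o(1)\right)\le2e^{\delta(1-2\delta)L}.
\]
Dividing by $H^\delta$ and averaging over $\omega$ gives
\begin{equation}\label{eq:high}
\E\,\pi\left[Z_t\mathbf 1_{\{Z_t>H\}}\right]\le2e^{-\delta^2L}.
\end{equation}

Suppose that the weight of $\omega$ first becomes negative at step $i$, and put $g=\gamma_i\ip{u_\omega}{R\zeta_i}$. Since $0\le W_i(\omega)\le Z_{i-1}(\omega)$, we have $|g|>1$ and $|Z_i(\omega)|\le W_i(\omega)|g|^3$. The weight is constant afterward. By Lemma \ref{lem:spread}(c) and Inequality (\ref{eq:sure}), the negative part $Z_t^-$ therefore always satisfies
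\begin{equation}\label{eq:negative}
\pi[Z_t^-]\le\sum_{i\le t}\pi\left[W_i\,|\ip u{\gamma_iR\zeta_i}|^3\right]\lessapprox\Delta .
\end{equation}

The martingale $\pi[Z_t]$ starts at $1$ and has increments $\gamma_i\ip{\pi[W_iu]}{R\zeta_i}$. Their conditional variances are at most $\gamma_i^2\|\pi[W_iu]\|^2\|RQ_iR\|\lessapprox\gamma_i^2$. Hence
\begin{equation}\label{eq:mass}
\E(\pi[Z_t]-1)^2\lessapprox1/s .
\end{equation}

Since $0\le\hZ_t\le\max\{Z_t,0\}$, we have
\[
\pi\left[|Z_t-\hZ_t|\right]=(\pi[Z_t]-1)+2\pi[Z_t^-]+(1-\pi[\hZ_t]).
\]
The last term lies in $[0,1]$ and is at most $|\pi[Z_t]-1|+\pi[Z_t\mathbf 1_{\{Z_t>H\}}]$. By Inequalities (\ref{eq:high})--(\ref{eq:mass}), each of the three terms has mean square $\lessapprox\Delta$.
\end{proof}

\subsection{Bounds on the Covariances}

\begin{lemma}\label{lem:B}
Inequality (\ref{eq:B}) holds for $1\le t\le s$. Moreover, for $1\le t<l\le s$,
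\begin{equation}\label{eq:W}
\E\|\Sigma[W_{l,t}]-\Sigma\|_F^2\lessapprox\Delta/s .
\end{equation}
\end{lemma}

\begin{proof}
The matrices $\Sigma[Z_{l,t}]$ form a martingale starting at $\Sigma$. Put $\nu(\omega)=\pi(\omega)W_{l,t}(\omega)$. By Equation (\ref{eq:update}),
\[
\E_{t-1}\left\|\Sigma[Z_{l,t}]-\Sigma[Z_{l,t-1}]\right\|_F^2
=\gamma_{lt}^2\sum_{\omega,\omega'}\nu(\omega)\nu(\omega')\ip{RQ_tRu_\omega}{u_{\omega'}}\ip{u_\omega}{u_{\omega'}}^2 .
\]
For fixed $\omega$, apply H\"older's inequality with exponents $3$ and $3/2$ to the sum over $\omega'$. By Lemma \ref{lem:spread}(c) and Inequality (\ref{eq:sure}), that sum is
\[
\lessapprox\|RQ_tRu_\omega\|\,\|u_\omega\|^2\,\Delta/s\lessapprox\Delta .
\]
Since $\sum_t\gamma_{lt}^2\le\tau/s$, it follows that $\E\|\Sigma[Z_{l,t}]-\Sigma\|_F^2\lessapprox\Delta/s$. Applying Lemma \ref{lem:spread}(b) to $Z_{l,t}-\hZ_{l,t}$ and using Lemma \ref{lem:A}, we get
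\begin{equation}\label{eq:hat}
\E\|\Sigma[\hZ_{l,t}]-\Sigma\|_F^2\lessapprox\Delta/s\qquad(0\le t<l).
\end{equation}
As $\|\bar u_t\bar u_t^T\|_F^2\lessapprox s^{-2}$, this proves Inequality (\ref{eq:B}).

It remains to account for $\chi_t$. Let $|Q_t-\Sigma|$ denote the matrix absolute value. By Equation (\ref{eq:isotropic}) and the inequality $1-z^{-1/2}\le z-1$ for $z\ge1$,
\[
1-\chi_t(\omega)\le\frac1{m'}\,u_\omega^TR\,|Q_t-\Sigma|\,Ru_\omega .
\]
Multiplying by $\hZ_{l,t-1}$ and averaging, we find by Lemma \ref{lem:spread}(b) that
\[
\pi\left[\hZ_{l,t-1}-W_{l,t}\right]\le\frac{\|R\|^2}{m'}\,\|\Sigma[\hZ_{l,t-1}]\|_F\,\|Q_t-\Sigma\|_F\lessapprox\sqrt s\,\|Q_t-\Sigma\|_F .
\]
The right side has mean square $\lessapprox\Delta$. Lemma \ref{lem:spread}(b), applied to the nonnegative function $\hZ_{l,t-1}-W_{l,t}$, and Inequality (\ref{eq:hat}) now give Inequality (\ref{eq:W}).
\end{proof}

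\subsection{Bounds on the Means}

\begin{lemma}
Inequality (\ref{eq:C}) holds for $1\le l\le s$.
\end{lemma}

\begin{proof}
Since $\pi[u]=0$, Equation (\ref{eq:update}) gives $\pi[Z_{l,l-1}u]=\sum_{t<l}\gamma_{lt}\Sigma[W_{l,t}]R\zeta_t$. As $\bar u_l=\pi[\hZ_{l,l-1}u]$, we have
\[
r_l=\pi\left[(\hZ_{l,l-1}-Z_{l,l-1})u\right]+\sum_{t<l}\gamma_{lt}\left(\Sigma[W_{l,t}]-\Sigma\right)R\zeta_t .
\]
The first term has mean square $\lessapprox\Delta/s$ by Lemmas \ref{lem:spread}(b) and \ref{lem:A}. The second is a sum of martingale differences. By Inequalities (\ref{eq:sure}) and (\ref{eq:W}), its mean square is at most
\[
\sum_{t<l}\gamma_{lt}^2\,\E\left[\|\Sigma[W_{l,t}]-\Sigma\|_F^2\,\|RQ_tR\|\right]\lessapprox\frac1s\cdot\frac\Delta s\cdot s=\frac\Delta s .\qedhere
\]
\end{proof}

All three estimates are now established, so Theorems \ref{thm:realize} and \ref{thm:main} are proved.

\section{Uniform Bounds for Small Errors}\label{sec:small}

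For Theorem \ref{thm:order}, one round of random choices followed by one greedy choice is enough, as in the discrepancy argument of Erd\H os and Spencer \cite{ES}. The comparison with the sphere is supplied by the inequality of Sidel'nikov \cite{Sid}, which is the real form of Welch's bound \cite{Welch}. For unit vectors $b_1,\dots,b_n\in\R^m$ and every integer $q\ge1$, it states that
\begin{equation}\label{eq:sid}
\frac1{n^2}\sum_{i,j}\ip{b_i}{b_j}^{2q}\ge\frac{1\cdot3\cdots(2q-1)}{m(m+2)\cdots(m+2q-2)} .
\end{equation}
The right side is the $q^{\text{th}}$ moment of the radial factor for a line in $\R^m$.

\begin{proof}[Proof of Theorem \ref{thm:order}]
The upper bound follows from Theorem \ref{thm:classical} and the identity matrix. For the lower bound, let $A\in\R^{m\times N}$ be $(s,\epsilon)$-RIP, and put $k=\lfloor s/2\rfloor\ge s/3$ and $r=\frac1{32}\log(eN/s)$. We show that $m\ge c\min\{N,\ rk/\epsilon^2\}$. All constants in this proof are absolute.

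Normalize the columns of $A$, and let $M$ be their Gram matrix minus the identity. Every $s\times s$ principal submatrix of $M$ has norm at most $2\epsilon/(1-\epsilon)\le4\epsilon$. Therefore,
\begin{equation}\label{eq:top}
\text{if $x$ is $k$-sparse, then any $k$ entries of $Mx$ have Euclidean norm at most }4\epsilon\|x\| .
\end{equation}
In particular, $|M_{ij}|\le4\epsilon$ and $\frac1N\sum_iM_{ij}^2\le16\epsilon^2/k$ for each $j$. Inequality (\ref{eq:sid}) with $q=1$ gives $1/m\le1/N+16\epsilon^2/k$, which settles the case $r<1$. From now on, let $r\ge1$.

Let $x=\sum_{h=1}^k\sigma_he_{i_h}$, where the indices $i_h$ and the signs $\sigma_h$ are uniform and independent. Then $\|x\|^2$ has mean $k$ and variance at most $2k^2/N$, so it exceeds $2k$ with probability at most $2/N$. Put $t=6\epsilon$. When $\|x\|^2\le2k$, Statement (\ref{eq:top}) shows that fewer than $k$ entries of $Mx$ exceed $t$ in absolute value. The expected number of such entries is thus at most $k+2\le3k$. Hence there is a set $S$ of at least $N/2$ indices $j$ with
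\[
\pP{|(Mx)_j|>t}\le6k/N .
\]

Fix $j\in S$. The variable $Y=(Mx)_j$ is a sum of $k$ independent copies of the symmetric variable $\xi_j=\sigma_1M_{ji_1}$, and $|\xi_j|\le t$. By L\'evy's inequality, some partial sum exceeds $t$ in absolute value with probability at most $12k/N\le6e^{1-32r}\le e^{-2r}$. We now use Hoffmann-J\o rgensen's stopping argument \cite{HJ}. When a partial sum first exceeds $2(n-1)t$ in absolute value, it is at most $(2n-1)t$, so the walk must move by more than $t$ again to exceed $2nt$. By induction, $\pP{|Y|>2nt}\le e^{-2rn}$ for every integer $n\ge0$. Consequently,
\[
\left(\E\cosh\frac{r\xi_j}{2t}\right)^k=\E e^{rY/(2t)}\le\sum_{n\ge0}e^{r(n+1)-2rn}\le e^{2r}.
\]
Keeping one nonconstant term in the series for $\cosh$, we obtain, for every integer $q\ge1$,
\[
\frac1N\sum_iM_{ij}^{2q}=\E\xi_j^{2q}\le(2q)!\left(\frac{2t}r\right)^{2q}\left(e^{2r/k}-1\right).
\]
Applying Inequality (\ref{eq:sid}) to the normalized columns indexed by $S$ yields
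\begin{equation}\label{eq:moments}
\frac{1\cdot3\cdots(2q-1)}{m(m+2)\cdots(m+2q-2)}\le\frac2N+2\,(2q)!\left(\frac{2t}r\right)^{2q}\left(e^{2r/k}-1\right).
\end{equation}

If $r\le k$, take $q=1$. This gives $1/m\le2/N+C\epsilon^2/(rk)$, as required.

If $r>k$, take $q=\lceil r/k\rceil\le2r/k$. The left side of Inequality (\ref{eq:moments}) is at least $(q/(e(m+2q)))^q$, and its last term is at most $2(8et/k)^{2q}$. Since $\log N\ge16r$ and $3k\ge\log(1/\epsilon)$, we have $N^{-1/q}\le e^{-8k}\le\epsilon^2/k^2$. Taking $q^{\text{th}}$ roots therefore gives
\[
m+2q\ge c\,qk^2/\epsilon^2\ge c\,rk/\epsilon^2 .
\]
Finally, the columns of $A$ have length at most $\sqrt{3/2}$ and mutual distances at least $1$, so comparing volumes gives $N\le4^m$. Thus $2q\le4r\le\frac14\log N\le m$, and $m\ge c\,rk/(2\epsilon^2)$.
\end{proof}

\end{document}
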